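# Improved Bounds on the Size of Sorting Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** New upper bounds are given on the number of comparators needed to sort $N$ inputs. They rest on a bound on the non-polarizing part of a random comparator network that holds for all inputs simultaneously. The main result is that $(9.955+o(1))N\log_2 N$ comparators suffice. The smallest earlier constant known to us is $915$, and the best lower bound is $1.12$. The construction does not use the network of Ajtai, Komlós and Szemerédi. We also treat selection, and show that the $t$ largest inputs can be separated from the rest by $N\log_2 t+o(N\log N)$ comparators. This lowers the constant for the median from $1.893$ to $1$, and is asymptotically optimal when $N^{\Omega(1)}\le t=o(N)$.

**Index terms.** Sorting networks, selection networks, polarization, finite length scaling.

## I. Introduction

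A sorting network sorts $N$ values by a sequence of comparisons that is fixed in advance [1]. Batcher [2] gave simple networks with $O(N\log^2N)$ comparators. Ajtai, Komlós and Szemerédi (AKS) [3] showed that $O(N\log N)$ comparators suffice, which is optimal up to a constant factor.

The weakness of the AKS network is the size of this factor. Paterson [4] obtained depth about $6100\log N$, and Seiferas [5] simplified the analysis. (Throughout, $\log$ is to base 2.) Chvátal [6] obtained depth $1830\log N$ for large powers of two, and hence size $915N\log N$. Goodrich [7] gave a different network of size $O(N\log N)$, with a constant in the thousands. In the other direction, Kahale et al. [8] proved that $(1.12-o(1))N\log N$ comparators are necessary. To our knowledge these are the best bounds available, and it has remained open whether the optimal constant is small.

Much more is known for random inputs. On independent bits, a comparator performs the recursion $z\mapsto z^2$, $z\mapsto 2z-z^2$, which also underlies Valiant's majority formula [9] and Arıkan's polar codes [10] for the erasure channel. Leighton and Plaxton [11] analyzed this recursion and obtained networks of depth about $7.44\log N$ that sort most permutations. For a worst-case input the recursion fails, since the outcome of each step is only known to lie in an interval.

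The same difficulty arises for polar codes over general channels. Hassani, Alishahi and Urbanke [12] handled it by bounding a test function under the worst outcome in the interval. Goldin and Burshtein [13] improved the resulting rate by following the worst case over many steps together. We apply this idea to comparator networks. Here a single worst-case step gives no polarization at all, but in a randomly wired network no input can sustain such steps for long.

In this paper we use the resulting worst-case polarization bound to reduce the constant from $915$ to $9.955$. We also extend the method to selection networks. Two further ingredients have precedents. Chvátal [6] cuts down the number of binary patterns, using exact sorters, before applying a union bound to a random wiring. Leighton and Plaxton [11] set a few wires aside and merge them back at the end.

Section II reviews comparator networks and polarization. Section III bounds the non-polarizing part of a random network and deduces the bound for sorting. Section IV treats selection, and Section V discusses what remains open.

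## II. Background on Comparator Networks

A *comparator* acts on two wires, and places the minimum of their values on one and the maximum on the other. A *network* is a fixed sequence of comparators, and its *size* is their number. It *sorts* if its outputs, read in some fixed order, are nondecreasing for every input. Let $S(N)$ be the least size of a sorting network with $N$ inputs. Allowing an arbitrary output order does not change $S(N)$. We use the following standard facts [1, Section 5.3.4].

1. A network that sorts all binary inputs sorts all inputs. A network that brings the ones to $t$ designated outputs, for every binary input with exactly $t$ ones, always brings the $t$ largest values there.
2. Batcher's networks sort $s$ values with $O(s\log^2s)$ comparators, and merge two sorted lists of total length $s$ with $\frac12s\log s+O(s)$ comparators.
3. An input can be removed by fixing it to $-\infty$ and deleting the comparators that it meets. We may therefore round $N$ up.

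From now on all values are binary. The *density* of a set of wires is the fraction that carry a one. Every network preserves the number of ones.

The *butterfly* of order $m$ has $M=2^m$ wires and $mM/2$ comparators. It consists of two disjoint butterflies of order $m-1$, followed by comparators that join their corresponding outputs. Suppose that its inputs are independent Bernoulli$(p)$ bits, and let $Z_\sigma(p)$ be the probability that output $\sigma\in\{0,1\}^m$ is one. Then $Z_\emptyset(p)=p$ and
$$Z_{\sigma0}=Z_\sigma^2,\qquad Z_{\sigma1}=2Z_\sigma-Z_\sigma^2 .$$
Each $Z_\sigma$ is an increasing bijection of $[0,1]$. Following [12], take the test function $f(z)=(z(1-z))^{2/3}$. The Appendix verifies that
$$\tfrac12\left[f(z^2)+f(2z-z^2)\right]\le\tfrac56f(z).\tag{1}$$
Since $\min(z,1-z)\le 2\cdot4^{-1/3}f(z)$ and $f(p)\le4^{-2/3}$, iterating (1) gives
$$\frac1M\sum_\sigma\min\{Z_\sigma(p),1-Z_\sigma(p)\}\le\frac12\left(\frac56\right)^m.\tag{2}$$

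Entropies are measured in nats. We write $h$ for the binary entropy function and $D(p\|z)$ for the binary divergence. We need the following refinement of Pinsker's inequality [14]. For $0<z\le\frac12$ and $0\le p\le1$,
$$D(p\|z)\ge\varphi(z)(p-z)^2,\qquad \varphi(z)=\frac{1}{1-2z}\ln\frac{1-z}{z}.\tag{3}$$
The function $\varphi$ decreases to $\varphi(\frac12)=2$.

## III. Improved size bounds for sorting networks

The construction has three parts. The first network reduces the number of possible binary patterns, without attempting to order them. The second approximately sorts all of the remaining patterns. The third step turns repeated approximate sorting into exact sorting of almost all the wires.

Consider a set of wires of density $z$ that is divided into pairs, with a comparator on each pair. Let a fraction $a$ of the pairs hold two ones, a fraction $2b$ hold different values, and a fraction $c$ hold two zeros. Thus $z=a+b$. The minima have density $a=z-b$, and the maxima have density $1-c=z+b$. Let $(X,Y)$ equal $11,10,01,00$ with probabilities $a,b,b,c$, and define
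$$\Delta=h(z)-\frac{h(a)+h(c)}2,\qquad \kappa=\frac12I(X;Y)=h(z)-\frac12H(X,Y).$$
The quantity $\Delta$ measures the polarization achieved by this step. The quantity $\kappa$ measures how unlikely the step is under a random pairing.

The worst case $b=0$ has $\Delta=0$, so no test function of $z$ alone contracts. We therefore apply a test function to the sum of $h(z)$ and the values of $\kappa$ in all later steps. The following inequality is the one that we shall iterate. Fix
$$\alpha=0.9,\qquad\lambda=2^{-1/15.1}>0.9551 .$$

**Lemma 1.** *For all $a,b,c$ as above, and all $G_0\in[0,2h(a)]$ and $G_1\in[0,2h(c)]$,*
$$\frac{G_0^\alpha+G_1^\alpha}2\le\lambda\left(\Delta+\kappa+\frac{G_0+G_1}2\right)^\alpha.\tag{4}$$

*Proof.* By symmetry assume that $z\le\frac12$. The case $z=0$ is trivial. Put $v=z(1-z)$. The function $-h''(t)=1/(t(1-t))$ is convex, so Taylor's formula gives
$$\Delta=h(z)-\frac{h(z-b)+h(z+b)}2\ge\frac{b^2}{2v}.\tag{5}$$
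Conditioning on $X$ gives
$$2\kappa=z\,D\!\left(\tfrac az\,\middle\|\,z\right)+(1-z)\,D\!\left(\tfrac b{1-z}\,\middle\|\,z\right).\tag{6}$$

First suppose that $0.1\le z\le0.5$, and write $b=(1-\rho)v$. Then $a/z=z+\rho(1-z)$ and $b/(1-z)=z-\rho z$. By (3), (5) and (6),
$$1.105\,\Delta+\kappa\ge\frac v2\left[1.105(1-\rho)^2+\varphi(z)\rho^2\right]\ge\frac v2\left(\frac1{1.105}+\frac1{\varphi(z)}\right)^{-1}.$$
The last expression is at least $0.105\,h(z)$ provided that
$$0.21\cdot\frac{h(z)}v\cdot\left(\frac1{1.105}+\frac1{\varphi(z)}\right)\le1.\tag{7}$$
We have $h(z)/v=\sum_{k\ge0}[z^k+(1-z)^k]/(k+1)$, which is nonincreasing on $(0,\frac12]$.

- On $[0.15,0.5]$ we have $h(z)/v<3.32$ and $\varphi\ge2$. The left side of (7) is below $0.21\cdot3.32\cdot1.405<1$.
- On $[0.1,0.15]$ we have $h(z)/v<3.62$ and $\varphi>2.47$. The left side of (7) is below $0.21\cdot3.62\cdot1.31<1$.

Hence
$$\Delta+\kappa\ge0.105\,(h(z)-\Delta)=0.105\,\frac{h(a)+h(c)}2\ge0.0525\,\frac{G_0+G_1}2 .$$
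Now (4) follows from the concavity of $x^\alpha$, because $1.0525^{-0.9}<0.9551$.

Next suppose that $z<0.1$. Write $a=uz$ with $0\le u\le1$, and let $\ell=\ln(1/z)>\ln10$. From (5), (6) and $h(a)\le a\ln(e/a)$ we get
$$\Delta\ge\frac z2(1-u)^2,\qquad\kappa\ge\frac z2\,(u\ell-h(u)),\qquad h(a)\le z\left(u\ell+u+\frac1e\right).$$
Since $h(u)\le\ln2-2(u-\frac12)^2$ and $\ell/3-1/6>0.6$,
$$\frac1z\left(\Delta+\kappa-\frac{h(a)}6\right)\ge\frac{(1-u)^2}2+0.6u+\left(u-\frac12\right)^2-\frac{\ln2}2-\frac1{6e}\ge1.5u^2-1.4u+0.34 .$$
This quadratic has negative discriminant, so it is positive. Thus $\Delta+\kappa\ge G_0/12$. Hölder's inequality gives
$$\frac{G_0^\alpha+G_1^\alpha}2\le\left(\frac{\frac76G_0+G_1}2\right)^{0.9}\left(\frac{(6/7)^9+1}2\right)^{0.1}.$$
As $(6/7)^9<\frac14$, the last factor is below $0.625^{0.1}<0.9541$. This proves (4). ∎

We now use Lemma 1 to bound the number of output patterns of a randomly wired network.

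**Lemma 2.** *Let $d$ be sufficiently large, and let $s$ be a multiple of $2^{3d}$. There is a network with $s$ inputs and $ds/2$ comparators that has at most $\exp(25\lambda^ds)$ distinct outputs on $\{0,1\}^s$.*

*Proof.* Take a complete binary tree of depth $d$. A node $v$ at depth $j$ holds $s_v=s/2^j$ wires, and the root holds the inputs. At each internal node, apply an independent uniformly random permutation to the wires and compare consecutive pairs. Send the minima to the child $v0$ and the maxima to the child $v1$.

Feed a vector $x\in\{0,1\}^{s_v}$ into a node $v$. Its *profile* is the list of densities $z_u$ at all nodes $u$ of the subtree rooted at $v$. The profile determines the values $\Delta_u$ and $\kappa_u$ at the internal nodes. Define $e_u=0$ at the leaves, and otherwise
$$e_u=\kappa_u+\tfrac12(e_{u0}+e_{u1}).$$
Then $s_ve_v$ is the sum of $s_u\kappa_u$ over the internal nodes of the subtree.

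After the permutation, the content of a node $u$ is uniform among the vectors of density $z_u$. There are at least $e^{s_uh(z_u)}/(s+1)$ such vectors. At most $e^{s_uH(X,Y)/2}$ of them have given pair fractions $(a,2b,c)$. These fractions therefore occur with probability at most $(s+1)e^{-s_u\kappa_u}$. Exposing the permutations from the top down, we find that a fixed $x$ has a given profile with probability at most
$$(s+1)^{2^d}e^{-s_ve_v}.$$

There are fewer than $2^{d+1}$ nodes. For each node there are at most $(s+1)^{2^{d+1}}$ profiles, and at most $e^{s_vh(z_v)}$ vectors $x$ of density $z_v$. Put
$$\tau=\frac{2^{2d+2}\ln(s+1)}s ,$$
so that $s_v\tau\ge4\cdot2^d\ln(s+1)$. The expected number of pairs $(v,x)$ with $e_v>h(z_v)+\tau$ is at most
$$2^{d+1}(s+1)^{3\cdot2^d}(s+1)^{-4\cdot2^d}<1 .$$
We may thus fix the permutations so that
$$e_v\le h(z_v)+\tau\quad\text{for every node and every input.}\tag{8}$$

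Now fix an input to the root, and set $G_v=h(z_v)+\min\{e_v,h(z_v)\}$. Then $G_v\le2h(z_v)$. By (8), every internal node satisfies
$$\Delta_v+\kappa_v+\frac{G_{v0}+G_{v1}}2\le h(z_v)+e_v\le G_v+\tau .$$
Lemma 1 and the subadditivity of $x^\alpha$ give
$$\tfrac12\left(G_{v0}^\alpha+G_{v1}^\alpha\right)\le\lambda G_v^\alpha+\tau^\alpha .$$
Since $s\ge2^{3d}$, we have $\tau\le\tau^\alpha\le\lambda^d$ for large $d$. Also $h(z_v)\le h(z_v)^\alpha\le G_v^\alpha$. Iterating over the $d$ levels yields
$$2^{-d}\sum_{\text{leaves }v}h(z_v)\le\lambda^d(2\ln2)^\alpha+\frac{\tau^\alpha}{1-\lambda}\le24\lambda^d.\tag{9}$$

By (9), each attainable list of leaf densities accounts for at most $\exp(24\lambda^ds)$ outputs. The number of lists is at most $(s+1)^{2^d}\le e^{\tau s}\le\exp(\lambda^ds)$. ∎

The input still controls which leaves are nearly all zeros and which are nearly all ones, so this network does not approximately sort. However, its outputs are few enough that one permutation makes all of them behave like random inputs to a butterfly.

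**Lemma 3.** *Let $m$ be sufficiently large, let $M=2^m$, and let $s$ be a multiple of $M^4$. Let $\mathcal S\subseteq\{0,1\}^s$ satisfy $|\mathcal S|\le\exp(s/M^3)$. There is a network with $ms/2$ comparators, and an order of its outputs, such that the output for each $x\in\mathcal S$ differs from a sorted vector in at most $(5/6)^ms$ positions.*

*Proof.* Permute the inputs uniformly at random, divide them into $s/M$ groups, and apply a butterfly to each group. Define $\theta_\sigma$ by $Z_\sigma(\theta_\sigma)=\frac12$, and list all outputs in nonincreasing order of $\theta_\sigma$. For $p\in[0,1]$, let $y^p$ be the vector that is one exactly at the outputs with $\theta_\sigma<p$. This vector is sorted.

Put $\epsilon=(5/6)^m$, and suppose first that the inputs are independent Bernoulli$(p)$ bits. The distance between the output and $y^p$ is a sum of $s/M$ independent variables with values in $[0,M]$. By (2), its mean is at most $\epsilon s/2$. By Hoeffding's inequality [15], it exceeds $\epsilon s$ with probability at most
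$$\exp\left(-\frac{\epsilon^2s}{2M}\right)\le\exp\left(-\frac s{2M^2}\right).$$

Now let $x\in\mathcal S$ have density $p$. Its random permutation is distributed as these independent bits conditioned on having density exactly $p$. That event has probability at least $1/(s+1)$. Hence the probability that some $x\in\mathcal S$ fails is at most
$$(s+1)\exp\left(\frac s{M^3}-\frac s{2M^2}\right).$$
This is less than one for large $M$, since $s\ge M^4$. ∎

Approximate sorting leaves some values in the wrong part of the output. The next lemma lets us discard their wires later, when they have collected at the ends of sorted lists.

**Lemma 4.** *Let $y$ differ from a sorted vector in at most $D$ positions. Cut $y$ into consecutive blocks, and apply any network inside each block. Suppose that each block then contains a list of wires whose values are nondecreasing. Delete the first $D$ and the last $D$ wires of each list. The concatenation of the remaining lists is nondecreasing.*

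*Proof.* Choose a block such that the sorted vector is zero on all earlier blocks and one on all later blocks. Each earlier block of $y$ contains at most $D$ ones, and its network preserves this number. Any ones in its list lie in the last $D$ positions, so only zeros remain. In the same way, only ones remain in the later blocks. The list of the chosen block is nondecreasing by assumption. ∎

These lemmas combine to give the main theorem.

**Theorem 1.** *The least size of a sorting network with $N$ inputs satisfies*
$$S(N)\le9.955\,N\log N+O\!\left(N(\log N)^{4/5}\right).$$
*In particular, $S(N)<10N\log N$ for all sufficiently large $N$.*

*Proof.* Let $N$ be large, and set
$$r=\lfloor(\log N)^{1/5}\rfloor,\qquad m=\lceil3.81r\rceil,\qquad M=2^m,\qquad d=\lceil15.1(r^2+12r)\rceil .$$
Let $T$ be the largest integer with $2^{3d+(T+1)r^2}\le N$, and round $N$ up to a multiple of $2^{3d+Tr^2}$. This increases $N$ by a factor of at most $1+2^{-r^2}$, which is absorbed in the error term. We may therefore assume that $N=q\,2^{3d+Tr^2}$ with $q\le2^{2r^2}$.

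Starting with a single block of $N$ wires, we perform $T$ *rounds*. A round acts on each current block, of size $s$ say, as follows.

1. Apply the network of Lemma 2 to the block.
2. Perform $r$ *stages*. A stage applies the network of Lemma 3 to each current sub-block, and cuts its ordered outputs into $2^r$ equal consecutive sub-blocks.

A round divides the block size by $2^{r^2}$. Hence $s$ is always a multiple of $2^{3d}$, and every sub-block size is a multiple of $M^4$ and of $2^r$.

We must check the hypothesis on $\mathcal S$ in Lemma 3. Choose the networks stage by stage, and let $\mathcal S$ be the set of possible contents of the sub-block in question. Its content is a function of the output of step 1, so
$$\ln|\mathcal S|\le25\lambda^ds\le25\cdot2^{-r^2-12r}s .$$
The sub-block has size $s'\ge2^{-r^2}s$, and $M^3\le2^{11.43r+3}$. Thus $\ln|\mathcal S|\le s'/M^3$ for large $r$, as required.

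After the last round, the blocks have size $q2^{3d}=2^{O(r^2)}$. Sort each of them by Batcher's network, using $O(Nr^4)$ comparators in total. Since $T\le(\log N)/r^2$, the number of comparators used so far is at most
$$\frac N2\,T(d+rm)+O(Nr^4)\le\frac{15.1+3.81}2\,N\log N+O\!\left(N(\log N)^{4/5}\right).\tag{10}$$

Call a fixed list of output wires a *chain* if its values are nondecreasing for every binary input. Each final block is a chain. We now go through the stages in reverse order. Consider a stage that acted on a sub-block of size $s'$. All later comparators on its wires stay inside its $2^r$ parts. Lemma 4, with $D=\lfloor(5/6)^ms'\rfloor$, therefore joins the chains of these parts into one chain. Since $\log(6/5)>0.263$, the number of wires deleted is at most
$$2\cdot2^r(5/6)^ms'\le2\cdot2^{-r/500}s' .$$
There are $Tr\le\log N$ stages. We thus obtain a single chain that contains all but
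$$2N\,2^{-r/500}\log N=o(N/\log^2N)$$
of the wires.

Sort the remaining wires by Batcher's network, using $o(N)$ comparators. Merge them with the chain, using $\frac12N\log N+O(N)$ comparators. The resulting network sorts all binary inputs, and hence all inputs. Adding these costs to (10) gives the constant $9.455+0.5=9.955$. ∎

## IV. Size bounds for selection networks

### A. Background

Let $U(N,t)$ be the least size of a network that places the $t$ largest of its $N$ inputs on $t$ designated outputs, in any order. By symmetry we assume that $t\le N/2$. Alekseyev [16] (see also [1, Section 5.3.4]) proved that
$$U(N,t)\ge(N-t)\lceil\log(t+1)\rceil.\tag{11}$$
Yao [17] showed that this is asymptotically tight for fixed $t$. For $t=N/2$, Pippenger [18] obtained $(2+o(1))N\log N$. Jimbo and Maruoka [19] lowered the constant to any number above $3/\log3\approx1.893$, which is the best value known to us. As in [18], we first separate the values approximately and then remove the few misplaced ones.

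### B. Upper bound on the size

The proof of (11) shows that a comparator can at most double, on one of its two wires, the number of input ones needed to produce a one. Random tournaments come close to this limit.

**Lemma 5.** *Let $s$ be sufficiently large, and let $1\le w\le s\,2^{-2\sqrt{\log s}}$. There is a network with $s$ inputs and at most $s\log w+O(s(\log s)^{3/4})$ comparators with the following property. All but $O(s/\log^3s)$ of its outputs are zero for every binary input with at most $w$ ones.*

*Proof.* Set
$$Q=\lceil\log^4s\rceil,\qquad\gamma=(\log s)^{-1/4},\qquad\ell_0=\lceil6/\gamma\rceil,\qquad T=\ell_0+\left\lceil\frac{\log w}{\log(2-\gamma)}\right\rceil .$$
Initially all wires are *active*. In round $j=1,\ldots,T$, an independent uniformly random permutation $\pi_j$ assigns the active wires to slots. The slots form groups of size $Q$, and the fewer than $Q$ leftover wires are retired. In each group, $Q-1$ comparators bring the maximum to one wire, which is also retired.

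The size is at most $sT=s\log w+O(s(\log s)^{3/4})$. The number of retired wires is at most $T(s/Q+Q)=O(s/\log^3s)$. It remains to choose the permutations so that the final active wires are zero.

A *trace* starts from a set $A_T$ consisting of one final active wire. Given a set $A_j$ of wires active after round $j$, choose a set $B_j$ of input slots of that round. In every group that $A_j$ meets, $B_j$ must have exactly one more element than $A_j$, and it has no other elements. Then put $A_{j-1}=\pi_j^{-1}(B_j)$.

If an active wire carries a one after a round, then so does the retired maximum of its group. Consequently, a one on a final active wire yields a trace all of whose wires carry ones.

Call $A_j$, with $j\ge1$, *bad* if $\ell_0\le|A_j|\le w$ and it meets fewer than $(1-\gamma)|A_j|$ groups of round $j$. The sizes in a trace increase at each step. If no set is bad, then once the sizes reach $\ell_0$ they grow by a factor of at least $2-\gamma$ until they exceed $w$. By the choice of $T$, this gives $|A_0|>w$. It therefore suffices to exclude bad sets.

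Consider traces whose first bad set is $A_j$, with $|A_j|=\ell$. The sizes of $A_T,\ldots,A_j$ sum to at most $\ell_0^2+3\ell$. There are at most $Q^{|B_i|}$ choices for each $B_i$. Given $\pi_T,\ldots,\pi_{j+2}$, uniformly random choices thus produce each candidate for $B_{j+1}$ with probability at least $s^{-1}Q^{-\ell_0^2-3\ell}$. So there are at most $sQ^{\ell_0^2+3\ell}$ candidates.

For each candidate, $A_j$ is a uniformly random $\ell$-subset of at least $s/2$ wires. Expose its elements one at a time. Each falls in a previously met group with conditional probability at most
$$x=4\ell Q/s\le2^{-\sqrt{\log s}} .$$
Hence $A_j$ is bad with probability at most $2^\ell x^{\gamma\ell}$. For large $s$ we have $2Q^3\le x^{-\gamma/2}$. The expected number of candidates that give a bad set is therefore at most
$$sQ^{\ell_0^2}x^{\gamma\ell/2}\le s^{-2+o(1)} .$$
Here we used that $x^{\gamma\ell/2}$ decreases in $\ell$, and is at most $s^{-3+o(1)}$ at $\ell=\ell_0$. The sum over $\ell$ and $j$ is $o(1)$, so suitable permutations exist. ∎

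**Theorem 2.** *Uniformly for $1\le t\le N/2$,*
$$U(N,t)\le N\log t+O\!\left(N(\log N)^{3/4}\right).$$
*Consequently $U(N,t)=(1+o(1))N\log t$ whenever $t=o(N)$ and $\log t/(\log N)^{3/4}\to\infty$.*

*Proof.* Let $m=\lceil(\log N)^{0.6}\rceil$, $d=61m$ and $\epsilon=(5/6)^m$. Round $N$ up to a multiple of $2^{3d}=N^{o(1)}$. Since $25\lambda^d\le2^{-3m}$ for large $N$, we may apply Lemma 2 followed by Lemma 3. This costs $O(Nm)$ comparators.

Consider an input with exactly $t$ ones. The output is within distance $\epsilon N$ of some sorted vector, and hence within distance $2\epsilon N$ of the sorted vector with $t$ ones. Put $w=\min\{t,\lceil\epsilon N\rceil\}$. The first $N-t$ wires contain at most $w$ ones, and the last $t$ wires contain at most $w$ zeros.

Apply Lemma 5 to the first $N-t$ wires. If $t\ge N/\log^3N$, apply it also to the last $t$ wires, with zeros and ones exchanged. Otherwise retire these $t$ wires. In each application the condition on $w$ holds for large $N$. The total cost is at most $N\log t+O(N(\log N)^{3/4})$.

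All active wires in the first part now carry zeros. The active wires in the second part, $t'$ in number, all carry ones. Sort the $O(N/\log^3N)$ retired wires by Batcher's network. They contain exactly $t-t'$ ones, which end on fixed wires. This proves the upper bound, and the last assertion follows from (11). ∎

## V. Discussion

We have shown that the leading constant in the size of an optimal sorting network is less than $10$. Together with [8], this gives
$$1.12-o(1)\le\frac{S(N)}{N\log N}\le9.955+o(1),$$
so the two bounds now differ by a factor of less than $9$. The exact constant remains open. Of our upper bound, $7.55$ comes from reducing the number of patterns, $1.905$ from the butterflies, and $0.5$ from the final merge. The first term offers the most room for improvement, through a better test function or a sharper count than (8).

The results are existence statements, since the permutations are chosen by the probabilistic method. They are also asymptotic. With our parameters the lower-order terms become negligible only for extremely large $N$, and we claim no advantage over Batcher's networks at practical sizes.

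If the leftover wires in Theorem 1 are sorted by the AKS network, then the same size bound holds with depth $O(\log N)$. We have not improved the constant in the depth, because these wires are sorted only after the chain has been formed. For selection, Theorem 2 determines the asymptotic size for a wide range of sublinear $t$, while a factor of two remains at the median.

## Appendix: Verification of inequality (1)

Put $A=z(1+z)$, $C=(1-z)(2-z)$ and $v=z(1-z)\in[0,\frac14]$. Then
$$f(z^2)+f(2z-z^2)=g\,f(z),\qquad g=A^{2/3}+C^{2/3},$$
and we must show that $g\le5/3$. We have $AC=2v+v^2$ and $A^2+C^2=4-12v+2v^2$. Moreover,
$$g^2=\frac{A^2+C^2}g+3(AC)^{2/3}.$$
If $g>5/3$, this identity forces $A^2+C^2+5(AC)^{2/3}>125/27$. It therefore suffices to prove that
$$5(2v+v^2)^{2/3}\le\tfrac{17}{27}+12v-2v^2.\tag{12}$$

For $x\ge0$ and $t>0$, the arithmetic–geometric mean inequality gives $x^{2/3}\le(2x/t+t^2)/3$. The choices $t=3/5$ and $t=3/4$ show that (12) follows from either of
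$$\tfrac{68}9v^2-\tfrac89v-\tfrac4{135}\le0,\qquad\tfrac{58}9v^2-\tfrac{28}9v+\tfrac{133}{432}\le0 .$$
The first holds at $v=0$ and $v=0.14$, and the second holds at $v=0.14$ and $v=0.25$. Both quadratics are convex, so together they cover $[0,\frac14]$.
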